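# Sharp isoperimetric inequalities for Brakke flows in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hershkovits bounded the extinction time, the swept volume and the parabolic measure of the space-time track of a singular mean curvature flow in terms of its initial mass. We prove all three bounds with their optimal constants, in every dimension and codimension, with no regularity or convexity assumption. In dimension at least two, the shrinking round sphere is the only extremal, and the comparison holds in Cartan–Hadamard manifolds of curvature at most $-\kappa\le0$. This gives the sharp hyperbolic filling inequality in every codimension. The main tool is the sharp $L^2$ Michael–Simon inequality for integral varifolds whose mean curvature is merely square integrable.

## 1. Introduction

Throughout, $N$ is a complete simply connected Riemannian manifold with sectional curvature at most $-\kappa\le 0$. The basic example is $N=\mathbb R^n$ with $\kappa=0$. We fix a dimension $k\ge1$. **When $k=1$ we take $\kappa=0$.** Let $\omega_k$ be the volume of the unit ball of $\mathbb R^k$, and let $\sigma_k$ be the area of the unit $k$-sphere.

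The *model space* is the simply connected $(k+1)$-manifold of constant curvature $-\kappa$. A geodesic sphere of area $M$ in it has mean curvature
$$H_*(M)=k\sqrt{(\sigma_k/M)^{2/k}+\kappa}.$$
Under mean curvature flow, its lifespan, its swept (that is, enclosed) volume and the time integral of its area are
$$\tau_*(M)=\int_0^M\frac{dz}{zH_*(z)^2},\qquad V_*(M)=\int_0^M\frac{dz}{H_*(z)},\qquad A_*(M)=\int_0^M\frac{dz}{H_*(z)^2}.$$
For $\kappa=0$ these are
$$\tau_*(M)=\frac{M^{2/k}}{2k\,\sigma_k^{2/k}},\qquad V_*(M)=\frac{M^{(k+1)/k}}{(k+1)\,\sigma_k^{1/k}},\qquad A_*(M)=\frac{M^{(k+2)/k}}{k(k+2)\,\sigma_k^{2/k}}.$$

A *round sphere* in $N$ is the boundary, with multiplicity one, of a distance-preserving copy of a closed ball of the model space. Such a copy is smooth and totally geodesic. Its concentric spheres therefore form a mean curvature flow, which we call a *shrinking round sphere*.

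### 1.1 Results

The standard definitions of Brakke flow and of Ilmanen's enhanced motion are recalled in Sections 5 and 6.

**Theorem 1.** *Let $(\mu_t)_{t\ge0}$ be a $k$-dimensional integral Brakke flow in $N$ with $\sup_t\mu_t(N)<\infty$. Suppose $\mu_0$ has compact support and mass $M_0>0$. Let $\tau=\sup\{t:\mu_t\neq0\}$. Then*
$$\tau\le\tau_*(M_0),\qquad \int_0^\infty\!\!\int|H|\,d\mu_t\,dt\le V_*(M_0),\qquad \int_0^\infty\mu_t(N)\,dt\le A_*(M_0).$$
*If $k\ge2$, equality in any one of these holds if and only if the flow is a shrinking round sphere.*

The next theorem gives the optimal forms of Theorems A, B and C of Hershkovits [Her]. Let $\pi:\mathbb R\times N\to N$ be the projection. Let $\operatorname{Fill}(T_0)$ be the least mass of an integral filling of a cycle $T_0$.

**Theorem 2.** *Let $T_0$ be a compactly supported integral $k$-cycle in $N$ of mass $M_0>0$. Let $(T,(\mu_t))$ be any enhanced motion starting from $T_0$. Then $S=\pi_\#T$ is an integral current with $\partial S=T_0$, and the following hold.*

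**(A)** $\ \tau\ge 2\,\big(\operatorname{Fill}(T_0)/M_0\big)^2$.

**(B)** $\ \operatorname{Fill}(T_0)\le\mathbf M(S)\le V_*(M_0)$.

**(C)** *If $N=\mathbb R^n$ and $T$ is carried by the rectifiable set $X$ with multiplicity $\vartheta$, then*
$$\int_X\vartheta\,d\mathcal H^{k+2}_{par}\le\frac{\pi}{2k(k+2)^2\,\sigma_k^{2/k}}\;M_0^{(k+2)/k}.$$

*All three bounds are optimal for every $k$. If $k\ge2$, equality in (C), or $\mathbf M(S)=V_*(M_0)$, forces $(\mu_t)$ to be a shrinking round sphere.*

Here $\mathcal H^{k+2}_{par}$ is the Hausdorff measure of the metric $\max\{|t-s|^{1/2},|x-y|\}$, with gauge $\omega_{k+2}(\operatorname{diam}/2)^{k+2}$.

Both theorems rest on a static inequality.

**Theorem 3.** *Let $\mu$ be an integral $k$-varifold in an open set $\Omega\subset N$, with generalized mean curvature $H\in L^2_{loc}(\mu)$.*

**(a)** *If $k\ge3$, then for every $v\in C^1_c(\Omega)$,*
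$$\sigma_k^{2/k}\Big(\int|v|^{\frac{2k}{k-2}}d\mu\Big)^{\frac{k-2}{k}}\le\int\Big[\frac{4}{k(k-2)}|\nabla v|^2+\Big(\frac{|H|^2}{k^2}-\kappa\Big)v^2\Big]d\mu .$$

**(b)** *Let $k\ge1$ and $\Omega=N$. If $\mu$ has compact support and mass $M>0$, then*
$$\int|H|^2\,d\mu\ge M\,H_*(M)^2 .$$
*If $k\ge2$, equality holds if and only if $\mu$ is a round sphere.*

### 1.2 Previous results and what is new

**Upper bounds for flows.** Evans and Spruck [ES] gave a non-sharp extinction bound in codimension one. In $\mathbb R^n$ and in any codimension, Hershkovits [Her] proved $\tau\le M_0^{2/k}/4\pi$ and $\mathbf M(S)\le M_0^{(k+1)/k}/\sqrt{4\pi}$. He also proved (C) with a non-sharp constant.

Choi, Du, Park and Youn [CDPY] recently proved the sharp extinction bound, with rigidity, for flows starting from the boundary of a smooth or Lipschitz domain in $\mathbb R^{k+1}$. They proved (C) for the level set flow of a smooth outward-minimizing boundary. Their method uses minimizing hulls and the avoidance principle, so it is specific to codimension one.

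Theorems 1 and 2 remove the restrictions on codimension, regularity and multiplicity, and they allow curved ambient spaces. The sharp bounds on the spatial and space-time tracks need no outward-minimizing hypothesis, which is new even for hypersurfaces.

**The lower bound.** In codimension one, (A) is due to Giga and Yama-uchi [GY]; see also [ST]. In higher codimension, [Her] has the constant $1$ in place of $2$.

**Fillings.** The inequality $\operatorname{Fill}(T_0)\le V_*(M_0)$, which says nothing about the flow, was known in these cases:

- in $\mathbb R^n$, by Almgren [Alm];
- for $k=2$, by Schulze [Sch], who used mean curvature flow;
- for $\kappa=0$, even in CAT(0) spaces, by OpenAI [OAI1] and Lytchak [Lyt];
- for $\kappa>0$ in codimension one, by OpenAI [OAI2] and by Agnoletto, Da Silva, Nardulli and Resende [ADNR].

To my knowledge it is new for $\kappa>0$, $k\ge3$ and higher codimension. Lytchak [Lyt, §1.2] asks whether his results extend to nonzero upper curvature bounds. Theorem 2 answers this for negative bounds and compactly supported cycles of dimension $k\ge2$ in smooth manifolds.

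**The static inequality.** Case and Mengesha [CM] proved Theorem 3 for smooth immersions of dimension $k\ge2$ into space forms. Related inequalities for submanifolds of Cartan–Hadamard manifolds appear in [ADNR, ChM], and other geometric inequalities for varifolds appear in [Gau, San, Tsi]. I claim no novelty in Theorem 3 for smooth submanifolds, or for $k\le2$ (see [Sch] for $k=2$).

The new case is that of varifolds with $k\ge3$ and only $H\in L^2$, which is the regularity that the time slices of a Brakke flow have. The proofs in [CM, OAI1, Lyt] construct a minimizer at the critical exponent, using an almost Euclidean Sobolev inequality at small scales. No such inequality is available a priori here.

**Method.** We follow the outline of [OAI1], as explained in [Lyt]: take a Yamabe-type minimizer, deform it towards an Aubin–Talenti bubble, and use a barycenter. The ODE comparison along the bubbles is in the spirit of Bakry and Ledoux [BL]. The new step is Lemma 6, which applies to *subcritical* minimizers. These exist on every varifold under consideration, and we need no regularity for them. The passage from the static inequality to flows follows the pattern of [ES, Sch, CDPY]. Section 6 adapts codimension-one ideas from [MR, ST, Tas].

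## 2. A pointwise identity

We identify an integral varifold with its weight $\mu$ and write $\theta\ge1$ for its multiplicity. The ambient gradient is $D$. Its tangential and normal parts are $\nabla$ and $D^\perp$. The trace over the approximate tangent plane is $\operatorname{tr}_\mu$. The mean curvature is defined by
$$\int\operatorname{div}_\mu Z\,d\mu=-\int H\cdot Z\,d\mu\qquad\text{for all vector fields } Z\in C^1_c(\Omega).$$
It is normal almost everywhere [Bra, 5.8]. For $f\in C^2(N)$ put $\Delta f=\operatorname{tr}_\mu D^2f+H\cdot Df$. Then
$$\int\nabla f\cdot\nabla\zeta\,d\mu=-\int\zeta\,\Delta f\,d\mu\quad(\zeta\in C^1_c(\Omega)),\qquad \Delta\psi(f)=\psi'(f)\Delta f+\psi''(f)|\nabla f|^2 .$$

Let $\varrho(r)=(\cosh(\sqrt\kappa\, r)-1)/\kappa$, with $\varrho(r)=r^2/2$ if $\kappa=0$. Put $d_y=d(y,\cdot)$ and $\rho_y=\varrho(d_y)$. The function $\rho_y$ is smooth. Direct computation and Hessian comparison give
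$$|D\rho_y|^2=2\rho_y+\kappa\rho_y^2,\qquad D^2\rho_y\ge(1+\kappa\rho_y)g.\tag{2.1}$$
For $s\ge0$ with $\kappa s<1$, set
$$W=\frac{|H|^2}{k^2}-\kappa,\qquad P=s+\rho_y,\qquad c_s=2s-\kappa s^2,$$
$$\mathcal E_{s,y}=\Big|D^\perp\rho_y+\frac PkH\Big|^2+\frac{2P}{k}\Big(\operatorname{tr}_\mu D^2\rho_y-k(1+\kappa\rho_y)\Big).$$
Both terms of $\mathcal E_{s,y}$ are nonnegative. Use $|\nabla P|^2=2\rho_y+\kappa\rho_y^2-|D^\perp\rho_y|^2$ and expand the square. This gives, $\mu$-almost everywhere,
$$\frac2kP\Delta P-|\nabla P|^2+WP^2=c_s+\mathcal E_{s,y}.\tag{2.2}$$

**Lemma 4.** *Let $\gamma=2^{1+k/2}\omega_k$ and $0\le f\in L^1(\mu)$. For $\mu$-a.e. $y$,*
$$\liminf_{s\downarrow0}\int f\,\frac{c_s+\mathcal E_{s,y}}{P^{k/2+1}}\,d\mu\ \ge\ \gamma\,\theta(y)f(y)+\int f\,\frac{\mathcal E_{0,y}}{\rho_y^{k/2+1}}\,d\mu .$$

*Proof.* For the term with $\mathcal E_{s,y}$, apply Fatou's lemma. For the other term, the layer cake formula gives
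$$2s\int\frac{f\,d\mu}{P^{k/2+1}}=(k+2)\int_0^\infty(1+z)^{-k/2-2}\Big(s^{-k/2}\int_{\{\rho_y<sz\}}f\,d\mu\Big)dz .$$
For $\mu$-a.e. $y$, the bracket tends to $\theta(y)f(y)\omega_k(2z)^{k/2}$. Now use Fatou's lemma, the limit $c_s/2s\to1$, and $\int_0^\infty z^{k/2}(1+z)^{-k/2-2}dz=2/(k+2)$. ∎

## 3. Proof of Theorem 3(a)

Let $k\ge3$ and put
$$m=\frac{k-2}2,\qquad p=2+\frac2m=\frac{2k}{k-2},\qquad a=\frac4{k(k-2)}.$$
By shrinking $\Omega$ around the support of the test function, we may assume that $\Omega$ is bounded, that $0<M:=\mu(\Omega)<\infty$, and that $H\in L^2(\mu)$.

### 3.1 Subcritical minimizers

Let $\mathcal D$ be the completion of $C^1_c(\Omega)$ for
$$\|v\|_{\mathcal D}^2=\int\big(|\nabla v|^2+(1+|H|^2)v^2\big)d\mu .$$
The identity $\int\nabla v\cdot Z\,d\mu=-\int v(\operatorname{div}_\mu Z+H\cdot Z)\,d\mu$ shows that $\nabla$ is closable, so $\mathcal D\subset L^2(\mu)$. Call $F\in C^1(\mathbb R)$ *admissible* if $F(0)=0$ and $F'$ is bounded. By approximation, $\mathcal D$ is stable under composition with admissible functions and under multiplication by functions in $C^1(N)$. The usual chain and product rules hold.

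**Lemma 5.** *The space $\mathcal D$ embeds continuously in $L^p(\mu)$, and compactly in $L^q(\mu)$ for $2\le q<p$.*

*Proof.* Embed a neighborhood of $\overline\Omega$ isometrically in a Euclidean space. There the mean curvature of $\mu$ is at most $|H|+C$. The non-sharp Michael–Simon inequality for varifolds [Sim, 18.6] gives
$$\|f\|_{k/(k-1)}\le C\int\big(|\nabla f|+(1+|H|)f\big)d\mu\qquad(0\le f\in C^1_c(\Omega)).$$
Taking $f=|v|^{2(k-1)/(k-2)}$ and using Cauchy–Schwarz, we get $\|v\|_p\le C\|v\|_{\mathcal D}$.

By the chain rule, $\|\cdot\|_{\mathcal D}^2$ is a Dirichlet form. Since it satisfies a Sobolev inequality, its semigroup maps $L^2$ boundedly to $L^\infty$ at positive times [Dav, Theorem 2.4.2]. As $\mu$ is finite, the semigroup is Hilbert–Schmidt. Hence the generator has compact resolvent, which means that $\mathcal D\to L^2$ is compact. Interpolation with $L^p$ finishes the proof. ∎

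Define
$$Q(v_1,v_2)=\int(a\nabla v_1\cdot\nabla v_2+Wv_1v_2)\,d\mu,\qquad Q(v)=Q(v,v).$$
Fix $\alpha\in[m,2m]$ and put
$$q=2+\frac2\alpha\le p,\qquad\lambda=\inf\{Q(v):v\in\mathcal D,\ \|v\|_q=1\}.$$

The form $Q(v)+(\kappa+1)\|v\|_2^2$ is equivalent to $\|v\|^2_{\mathcal D}$, so minimizing sequences are bounded in $\mathcal D$. They may be taken nonnegative, by replacing $v$ with $\sqrt{v^2+\varepsilon^2}-\varepsilon$ and renormalizing. If $\alpha>m$, Lemma 5 therefore gives a minimizer $u\ge0$. The case $\alpha=m$ is used only for rigidity, and in that case we *assume* that a minimizer $u\ge0$ is given. In both cases
$$Q(u,\zeta)=\lambda\int u^{q-1}\zeta\,d\mu\qquad(\zeta\in\mathcal D).\tag{3.1}$$
Let $\mathbb E$ denote integration against the probability measure $\nu=u^q\mu$. Put
$$w=u^{1/m},\qquad\beta_\alpha=\alpha\int_0^\infty\frac{z^{\alpha-1}\,dz}{(1+z)^{2\alpha+2}}=\frac{\Gamma(\alpha+1)\Gamma(\alpha+2)}{\Gamma(2\alpha+2)}.$$

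Fix $y\in N$ and $s>0$ with $\kappa s<1$, and let $U=P^{-m}$. By (2.2),
$$LU:=-a\Delta U+WU=P^{-k/2-1}(c_s+\mathcal E_{s,y})>0.\tag{3.2}$$
We have $\nabla(Uf_1)\cdot\nabla(Uf_2)=U^2\nabla f_1\cdot\nabla f_2+\nabla U\cdot\nabla(Uf_1f_2)$. Integration by parts gives
$$Q(Uf_1,Uf_2)=\int\big(aU^2\nabla f_1\cdot\nabla f_2+f_1f_2\,U\,LU\big)d\mu\tag{3.3}$$
for $f_1,f_2\in C^1_c(\Omega)$. This extends to $\mathcal D$, because $|LU|\le C(1+|H|^2)$.

Let $h=u/U\in\mathcal D$. Taking $f_1=f_2=h$ in (3.3) gives
$$\lambda\ge c_s\int u^2P^{-2}\,d\mu>0.\tag{3.4}$$
For admissible $F$, taking $\zeta=UF(h)$ in (3.1) gives
$$\int\big(aU^2F'(h)|\nabla h|^2+hF(h)\,U\,LU\big)d\mu=\lambda\,\mathbb E\big[F(h)/h\big].\tag{3.5}$$
Here $0<h<\infty$ holds $\nu$-almost everywhere.

### 3.2 An upper bound for a weighted moment

**Lemma 6.** *For all such $y$ and $s$,*
$$\big(2\,\mathbb E[wP]\big)^m\,\beta_\alpha\int u\,LU\,d\mu\le\lambda .$$

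*Proof.* For $t>0$ define the admissible functions
$$J(z)=z\,(1+t|z|^{1/\alpha})^{-\alpha},\qquad F(z)=\int_0^zJ'(r)^2\,dr .$$
Then $J'(z)=(1+t|z|^{1/\alpha})^{-\alpha-1}$. Cauchy–Schwarz gives $J(z)^2\le zF(z)$ for $z\geq0$. Since $LU>0$, the definition of $\lambda$, (3.3) and (3.5) give
$$\lambda\|UJ(h)\|_q^2\le Q(UJ(h))\le\lambda\,\mathbb E[F(h)/h].\tag{3.6}$$

Put $\phi=h^{1/\alpha}$ and
$$Z(t)=\mathbb E\,(1+t\phi)^{-2\alpha-2},\qquad Y(t)=\int_0^1Z(tr^{1/\alpha})\,dr=\alpha t^{-\alpha}\int_0^tZ(z)z^{\alpha-1}dz .$$
Since $\alpha q=2\alpha+2$, we have $\|UJ(h)\|_q^q=Z(t)$. Also $\mathbb E[F(h)/h]=Y(t)$. Thus (3.6) says that
$$Y+\frac t\alpha Y'=Z\le Y^{1+1/\alpha}.$$
For $\eta=Y^{-1/\alpha}\ge1$ this reads $t\eta'\ge\eta-1$. Hence $(\eta-1)/t$ is nondecreasing, and it has a finite limit as $t\downarrow0$.

By monotone convergence, $(1-Y(t))/t\to2\alpha\,\mathbb E\phi$ as $t\downarrow0$. So $c:=\mathbb E\phi$ is finite, and the limit of $(\eta-1)/t$ is $2c$. We conclude that
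$$Y(t)\le(1+2ct)^{-\alpha}\qquad(t>0).\tag{3.7}$$

We use (3.7) at both ends. Multiplying by $t^\alpha$ and letting $t\to\infty$ gives
$$\beta_\alpha\,\mathbb E[1/h]\le(2c)^{-\alpha}.\tag{3.8}$$
Next, subtract $1-2\alpha ct$ from both sides of (3.7), divide by $t^2$, and let $t\downarrow0$. Fatou's lemma applies, because $(1+x)^{-2\alpha-2}-1+(2\alpha+2)x\ge0$. It gives
$$(\alpha+1)(2\alpha+3)\frac{\alpha}{\alpha+2}\,\mathbb E\phi^2\le2\alpha(\alpha+1)c^2 .$$
In particular $\mathbb E\phi^2\le2c^2$.

Now $wP=h^{1/m}=\phi^j$, where $j=\alpha/m\in[1,2]$. Hölder's inequality and (3.8) give
$$2\,\mathbb E[wP]\le2c^{2-j}(2c^2)^{j-1}=(2c)^{\alpha/m}\le\big(\beta_\alpha\mathbb E[1/h]\big)^{-1/m}.$$
Finally, apply (3.5) to the increasing function $F(z)=z/(\varepsilon+|z|)$. Drop the gradient term and let $\varepsilon\downarrow0$. This gives $\int u\,LU\,d\mu\le\lambda\,\mathbb E[1/h]$, and the lemma follows. ∎

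Since $P\ge s$, Lemma 6 shows that $\mathbb Ew<\infty$. Hence
$$\Psi(y)=\mathbb E[w\rho_y]$$
is a smooth function on $N$. For $\nu$-a.e. $y$, define
$$\Theta(y)=\theta(y)+\frac1{\gamma\,u(y)}\int u\,\frac{\mathcal E_{0,y}}{\rho_y^{k/2+1}}\,d\mu\ \ge1 .$$
Let $s\downarrow0$ in Lemma 6, and use (3.2), Lemma 4 and $2^m\gamma=2^k\omega_k$. We obtain
$$w(y)\Psi(y)\le\Big(\frac{\lambda}{2^k\omega_k\,\beta_\alpha\,\Theta(y)}\Big)^{1/m}\qquad\text{for $\nu$-a.e. }y.\tag{3.9}$$

### 3.3 A lower bound for the same moment

**Lemma 7.** $\ \lambda\,\mathbb E[w\Psi]\ge M^{-(p-q)/q}$.

*Proof.* The function $\Psi$ is positive and proper, so it attains its minimum at some point $b$. Put
$$A=\Psi(b),\qquad B=\mathbb Ew+\kappa A,\qquad s=A/B,\qquad P=s+\rho_b .$$
Then $s>0$ and $\kappa s<1$. By (2.1), $D^2\Psi\ge(\mathbb Ew+\kappa\Psi)g$. ODE comparison along geodesics from $b$ gives $\Psi\ge A+B\rho_b=BP$. Also $\mathbb E[wP]=s\,\mathbb Ew+A=Bc_s$. Therefore
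$$\mathbb E[w\Psi]\ge B\,\mathbb E[wP]=(\mathbb E[wP])^2/c_s .$$
Multiplying by (3.4), we get
$$\lambda\,\mathbb E[w\Psi]\ge\Big(\int u^2P^{-2}d\mu\Big)\Big(\int u^qwP\,d\mu\Big)^2 .$$
Let $x=q/(2q+p)\le1/3$. Then $u^q=(u^2P^{-2})^x(u^qwP)^{2x}$. Since $\int u^qd\mu=1$, Hölder's inequality shows that the right side above is at least $M^{-(1-3x)/x}=M^{-(p-q)/q}$. ∎

### 3.4 Conclusion

Integrate (3.9) against $\nu$ and use Lemma 7. Since $m+1=k/2$, we get
$$\lambda^{k/2}\,\big(\mathbb E\,\Theta^{-1/m}\big)^m\ \ge\ 2^k\omega_k\,\beta_\alpha\,M^{-m(p-q)/q}.\tag{3.10}$$
By the duplication formula,
$$2^k\omega_k\beta_m=\frac{2^k\pi^{k/2}\,\Gamma(k/2)}{\Gamma(k)}=\frac{2\pi^{(k+1)/2}}{\Gamma((k+1)/2)}=\sigma_k .$$
Since $\Theta\ge1$, it follows that $\liminf_{\alpha\downarrow m}\lambda\ge\sigma_k^{2/k}$. For $v\in C^1_c(\Omega)$, let $\alpha\downarrow m$ in $Q(v)\ge\lambda\|v\|_q^2$. This proves Theorem 3(a). ∎

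## 4. Proof of Theorem 3(b)

The claimed inequality is equivalent to $\int W\,d\mu\ge\sigma_k^{2/k}M^{1-2/k}$. Round spheres give equality.

### 4.1 The inequality for $k\ge2$

We prove the inequality and show that equality implies
$$\theta(y)=1\quad\text{and}\quad\mathcal E_{0,y}(x)=0\qquad\text{for }\mu\otimes\mu\text{-a.e. }(x,y).\tag{4.1}$$

For $k\ge3$, take $v=1$ on $\operatorname{spt}\mu$ in part (a). If equality holds, the constant $u=M^{-1/p}$ is a minimizer for $\alpha=m$, with $\lambda=\sigma_k^{2/k}$. Then (3.10) forces $\Theta=1$ almost everywhere, which is (4.1).

For $k=2$, identity (2.2) reads $\Delta\log P+W=P^{-2}(c_s+\mathcal E_{s,y})$. Integrate it and apply Lemma 4. For $\mu$-a.e. $y$ this gives
$$\int W\,d\mu\ge4\pi\,\theta(y)+\int\rho_y^{-2}\mathcal E_{0,y}\,d\mu .$$
Both claims follow.

### 4.2 Rigidity for $k\ge2$

Assume equality holds, so that (4.1) holds.

*The support is smooth and umbilic.* By Fubini's theorem and continuity in $y$, for $\mu$-a.e. $x$ we have $\mathcal E_{0,y}(x)=0$ for all $y\in\operatorname{spt}\mu$. Fix such an $x$, and consider the chart
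$$y=\exp_x(r\xi)\ \longmapsto\ z=\frac{2\varrho(r)}{\varrho'(r)}\,\xi\qquad(|\xi|=1).$$
The coefficient is $\frac2{\sqrt\kappa}\tanh\frac{\sqrt\kappa\,r}2$, or $r$ if $\kappa=0$. So the chart is a diffeomorphism onto a ball about $0$ in $T_xN$, or onto all of $T_xN$. It agrees with $\exp_x^{-1}$ to second order at $x$.

Since $D\rho_y(x)=-\varrho'(r)\xi$, the equation $D^\perp\rho_y(x)=-\rho_y(x)H(x)/k$ becomes
$$z^\perp=|z|^2\,H(x)/2k .$$
This defines a Euclidean $k$-sphere or $k$-plane through $0$. Its intersection with the image of the chart is connected. Hence $\operatorname{spt}\mu$ lies in a connected, properly embedded, smooth $k$-manifold $\Sigma$ that is umbilic at $x$.

Because $H$ is normal, the first variation of $\mu$ vanishes on vector fields tangent to $\Sigma$. So the multiplicity of $\mu$ is constant on $\Sigma$, and it equals $1$ by (4.1). Thus $\mu=\mathcal H^k\llcorner\Sigma$, and $\Sigma$ is compact. Since almost every $x$ could be used, $\Sigma$ is totally umbilic. By continuity, $\mathcal E_{0,y}(x)=0$ for all $x,y\in\Sigma$.

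*Its distances are those of a model sphere.* Fix $y\in\Sigma$ and let $f=\rho_y|_\Sigma$. By (2.1) and $\mathcal E_{0,y}=0$, we have $D^2\rho_y=(1+\kappa f)g$ on $T\Sigma$ and $D^\perp\rho_y=-fH/k$. Using umbilicity, we get
$$\nabla^2_\Sigma f=(1-Wf)g,\qquad|\nabla f|^2=2f-Wf^2 .$$
Differentiating the second equation and using the first gives $f^2\nabla W=0$. So $W$ is constant. Since $\int W\,d\mu>0$, we may write $W=R^{-2}$.

Now $\nabla^2_\Sigma(f-R^2)=-R^{-2}(f-R^2)g$. By Obata's theorem [Oba], $\Sigma$ is intrinsically a sphere of radius $R$. Integrating along its geodesics from $y$ gives
$$\rho_y(x)=R^2\big(1-\cos(d_\Sigma(x,y)/R)\big).$$
This is the law of cosines for the model sphere of radius $r$, where $\varrho'(r)=R$. So there is a bijection $\iota$ from that model sphere onto $\Sigma$ that preserves ambient distances. We write its points as $re$, with $e\in S^k$.

*It bounds a model ball.* Let $b$ be the midpoint of one antipodal pair $\iota(\pm re_0)$. Triangle comparison gives $d(b,\iota(re))\le r$ for every $e$. Since $d(\iota(re),\iota(-re))=2r$, the point $b$ is the midpoint of every antipodal pair. Thus $\iota(re)=\exp_b(rO(e))$ for unit vectors $O(e)$ with $O(-e)=-O(e)$.

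Angle comparison gives $\angle(O(e),O(e'))\le\angle(e,e')$. Replacing $e$ by $-e$ gives the reverse inequality. So $O$ preserves angles.

Extend $\iota$ by $\iota(te)=\exp_b(tO(e))$ for $0\le t\le r$. By hinge comparison, $\iota$ does not decrease distances. By comparison in the triangles $b,\iota(re),\iota(re')$, it does not increase them. Hence $\Sigma$ is a round sphere. ∎

### 4.3 The inequality for $k=1$

We must show that $\int|H|^2d\mu\ge4\pi^2/M$.

For a Borel set $A$ and a Lipschitz function $f$, let $n(s)$ be the number of points of the varifold in $A\cap\{f=s\}$, counted with multiplicity. Suppose $n\ge2$ almost everywhere between the essential infimum and supremum of $f$ on $A$. Then the increasing rearrangement $f^*$ of $f$ on $[0,\mu(A)]$ satisfies
$$4\int|(f^*)'|^2\le\int_A|\nabla f|^2d\mu.\tag{4.2}$$
Indeed, by the coarea formula, $2(f^*(x')-f^*(x))$ is at most the integral of $|\nabla f|$ over $A\cap\{f^*(x)<f<f^*(x')\}$. This set has measure at most $x'-x$. Apply Cauchy–Schwarz and sum over partitions.

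Put $\delta_A(Z)=\int_A(\operatorname{div}_\mu Z+H\cdot Z)\,d\mu$. Call $A$ a *leaf with root $b$* if $\mu(A)>0$ and $|\delta_A(Z)|\le|Z(b)|$ for all vector fields $Z$. We may always take $b\in\operatorname{spt}(\mu\llcorner A)$, since otherwise $\delta_A=0$.

Let $A$ be a leaf, and let $f$ be smooth away from $b$. Cut off $Z$ by functions of $f$ and use the coarea formula. For a.e. $s>f(b)$ this gives
$$\delta_{A\cap\{f>s\}}(Z)=-\sum_{A\cap\{f=s\}}\theta\,Z\cdot\frac{\nabla f}{|\nabla f|}.\tag{4.3}$$
For $A=N$ and smooth $f$, this holds for a.e. $s\in\mathbb R$. In particular, if $n(s)\le1$ and $A\cap\{f>s\}$ has positive measure, then that set is a leaf.

**Claim.** *Every leaf $A_0$ satisfies $\int_{A_0}|H|^2d\mu\ge\pi^2/\mu(A_0)$.*

Let $A$ be a leaf, and let $y$ be a point where $\mu\llcorner A$ has density at least $1$. The field $Z=D\sqrt{r^2+d_y^2}$ satisfies $|Z|\le1$ and $\operatorname{div}_\mu Z\ge r^2(r^2+d_y^2)^{-3/2}$. Letting $r\downarrow0$ gives $2\le1+\int_A|H|\,d\mu$. Hence $\mu(A)\ge\|H\|_2^{-2}$, so the infimum $\ell$ of the masses of leaves contained in $A_0$ is positive.

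Let $0<\varepsilon<\ell$. Choose a leaf $A\subset A_0$ with root $b$ and $\mu(A)<\ell+\varepsilon$, and take $f=d_b$. For a.e. $s\in(0,\operatorname{ess\,sup}_Af)$ we have $n(s)\ge1$. Otherwise (4.3) would split $A$ into two leaves, although $\mu(A)<2\ell$.

It follows that $\mu(A\cap\{f\le s\})\ge s$ in this range. So for $s>\varepsilon$ the set $A\cap\{f>s\}$ is too small to be a leaf, and $n(s)\ge2$ for almost every such $s$. Apply (4.2) to $(f-\varepsilon)_+$, whose rearrangement vanishes at $0$. The one-dimensional Poincaré inequality gives
$$\|(f-\varepsilon)_+\|_{L^2(A)}\le\mu(A)^{3/2}/\pi .$$
The field $Z=D(d_b^2/2)$ vanishes at $b$ and has $\operatorname{div}_\mu Z\ge1$. Therefore
$$\mu(A)\le\int_A|H|f\,d\mu\le\|H\|_{L^2(A_0)}\Big(\frac{\mu(A)}\pi+\varepsilon\Big)\mu(A)^{1/2}.$$
Letting $\varepsilon\downarrow0$ gives $\int_{A_0}|H|^2d\mu\ge\pi^2/\ell$, which proves the claim.

If there are two disjoint leaves, of masses $M_1$ and $M_2$, the claim gives
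$$\int|H|^2d\mu\ge\pi^2(M_1^{-1}+M_2^{-1})\ge4\pi^2/M .$$
Otherwise, by (4.3), the hypothesis of (4.2) holds on $A=N$ for every smooth $f$. Let $b$ minimize $\int d_b^2\,d\mu$. The normal coordinates $f_i$ at $b$ have mean zero. They satisfy $\sum|\nabla f_i|^2\le1$, because $\exp_b^{-1}$ is $1$-Lipschitz. By (4.2) and the Neumann Poincaré inequality on $[0,M]$,
$$\int d_b^2\,d\mu=\sum_i\int f_i^2\,d\mu\le\frac{M^3}{4\pi^2}.$$
Together with $M\le\int|H|\,d_b\,d\mu$ and Cauchy–Schwarz, this finishes the proof. ∎

## 5. Proof of Theorem 1

An *integral Brakke flow* is a family of Radon measures $(\mu_t)$ with the following properties. For a.e. $t$, $\mu_t$ is an integral $k$-varifold with mean curvature $H$. The function $1+|H|^2$ is locally integrable for $d\mu_t\,dt$. Finally,
$$\mu_{t_2}(\varphi)-\mu_{t_1}(\varphi)\le\int_{t_1}^{t_2}\!\!\int\big(-\varphi|H|^2+H\cdot D\varphi+\partial_t\varphi\big)\,d\mu_t\,dt\tag{5.1}$$
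for all $0\le t_1<t_2$ and all $0\le\varphi\in C^1_c([t_1,t_2]\times N)$. See [Lah] for the equivalence with the differential formulation used in [Her].

**The flow stays in a ball.** Suppose $\operatorname{spt}\mu_0\subset B_{r_0}(o)$. Choose a smooth, convex, $1$-Lipschitz function $f\ge0$ of $d_o$ that vanishes exactly on $\overline B_{r_0}(o)$. Let $\chi$ be a cutoff that equals $1$ on $B_j(o)$, is supported in $B_{2j}(o)$, and has $|D\chi|\le2/j$. For $\varphi=f\chi^2$ and $j\geq1$, the inner integral in (5.1) is at most
$$\int\big(f|D\chi|^2-\operatorname{div}_{\mu_t}(\chi^2Df)\big)d\mu_t\le C\mu_t(N)/j .$$
Letting $j\to\infty$ gives $\mu_t(f)=0$. So all supports lie in $\overline B_{r_0}(o)$, and test functions need not have compact support in space.

**The inequalities.** Put $M(t)=\mu_t(N)$ and $\mathcal W(t)=\int|H|^2d\mu_t$. By (5.1), $M$ is nonincreasing and $M'\le-\mathcal W$ almost everywhere. Let $G\in C[0,\infty)\cap C^1(0,\infty)$ satisfy $G(0)=0$ and $G'>0$. Since $G\circ M$ is nonincreasing, for finite $0\le t_1<t_2\le\tau$ we have
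$$\int_{t_1}^{t_2}G'(M)\,\mathcal W\,dt\le G(M(t_1))-G(M(t_2)).\tag{5.2}$$
By Theorem 3(b), for a.e. $t<\tau$,
$$1\le\frac{\mathcal W}{MH_*(M)^2},\qquad\int|H|\,d\mu_t\le\sqrt{M\mathcal W}\le\frac{\mathcal W}{H_*(M)},\qquad M\le\frac{\mathcal W}{H_*(M)^2}.\tag{5.3}$$
Apply (5.2) with $G=\tau_*$, $V_*$ and $A_*$ respectively. This proves the three inequalities.

**Equality.** A shrinking round sphere gives equality in all three. Conversely, let $k\ge2$ and suppose that equality holds in one of them. Then (5.2), for the corresponding $G$, is an equality on every subinterval, and $M(\tau)=0$. Moreover $\mathcal W=MH_*(M)^2$ almost everywhere.

So $M$ is locally absolutely continuous on $[0,\tau)$, with $M'=-\mathcal W=-MH_*(M)^2$. Thus $M(t)$ is the area of a shrinking model sphere, whose radius we call $r(t)$. By Theorem 3(b), for a.e. $t$ the measure $\mu_t$ is a round sphere of radius $r(t)$, with some center $b_t$. Call these times *good*.

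Now (5.1) is an equality for constants. Applying it to $C\pm\varphi$ shows that it is an equality for every $\varphi\in C^2(N)$. At good times $|H|=H_*(M)$. Hence $\hat\mu_t=\mu_t/M(t)$ has $\hat\mu_t(\varphi)$ locally absolutely continuous on $[0,\tau)$, with
$$\frac d{dt}\hat\mu_t(\varphi)=\hat\mu_t(H\cdot D\varphi)=-\hat\mu_t(\operatorname{tr}_{\mu_t}D^2\varphi).\tag{5.4}$$

Fix a good time $t_0$ and put $b=b_{t_0}$. By (2.1), the function $f(t)=\hat\mu_t(\rho_b)$ satisfies $f'\le-k(1+\kappa f)$. The function $\varrho(r(t))$ solves the corresponding equation and agrees with $f$ at $t_0$. So $f(t)\le\varrho(r(t))$ for $t\ge t_0$.

At a good time $t$, the strictly convex function $y\mapsto\hat\mu_t(\rho_y)$ has a critical point at $b_t$, with value $\varrho(r(t))$. Hence $b_t=b$ for good $t\ge t_0$. Since $t_0$ was arbitrary, all the centers coincide.

By weak continuity, $\mu_t$ is supported on $\partial B_{r(t)}(b)$ for every $t\in[0,\tau)$. At good times $H$ is radial. Apply (5.4) to functions that, away from $b$, are constant along rays from $b$. This shows that the radial projection of $\hat\mu_t$ to the unit sphere of $T_bN$ does not depend on $t$. So $\mu_0$ is a round sphere, and the flow consists of its concentric spheres. ∎

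## 6. Proof of Theorem 2

An *enhanced motion* starting from $T_0$ is a pair $(T,(\mu_t))$ with these properties:

1. $(\mu_t)$ is an integral Brakke flow with $\mu_0=\|T_0\|$ and $\mu_t(N)\le M_0$.
2. $T$ is a locally integral $(k+1)$-current in $\mathbb R\times N$, supported in $\{t\ge0\}$. Its boundary is $T_0$, placed in $\{0\}\times N$, and $\|T\|(\{t\}\times N)=0$ for every $t$.
3. The time slices satisfy $\|T_t\|\le\mu_t$ for a.e. $t$.

Ilmanen's elliptic regularization produces such a pair for every $T_0$; see [Ilm, 8.1] and [Her, Theorem 1.1 and the remark after it]. We use only these three properties.

**Proposition 8.** *The current $T$ has compact support, and*
$$\mathbf M(\pi_\#T)\le\int_0^\tau\!\!\int|H|\,d\mu_t\,dt .$$

*Proof.* Let $\bar\mu$ be the space-time measure $d\mu_t\,dt$. By Section 5 it has compact support, and $H\in L^2(\bar\mu)$.

*Step 1: $\operatorname{spt}T\subset\operatorname{spt}\bar\mu$.* Around a point outside $\operatorname{spt}\bar\mu$, choose a small coordinate ball $O$, disjoint from $\operatorname{spt}\bar\mu$, such that $C=T\llcorner O$ is an integral current. By property 3, almost every time slice of $C$ vanishes. Write $C_I$ for the restriction of $C$ to times in $I$. Then $\partial(C_I)=(\partial C)_I$ for all intervals $I$ whose endpoints avoid a null set.

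Shrinking $I$ to a point and using property 2, we see that neither $C$ nor $\partial C$ has mass on a single time level. Write $\mathbf N(\cdot)=\mathbf M(\cdot)+\mathbf M(\partial\,\cdot)$. For each $\varepsilon>0$ we can therefore partition time into finitely many such intervals with $\mathbf N(C_I)\le\varepsilon$, and $\sum_I\mathbf N(C_I)=\mathbf N(C)$.

Apply the deformation theorem [Sim, §29] to $C_I$ in the coordinate chart, with mesh $c\,\varepsilon^{1/(k+1)}$. For a large dimensional constant $c$ and small $\varepsilon$, the polyhedral part has less mass than one cell, so it vanishes. The flat norm of $C_I$ is then at most $c'\varepsilon^{1/(k+1)}\mathbf N(C_I)$. Summing over $I$ and letting $\varepsilon\downarrow0$ gives $C=0$.

*Step 2: $\bar\mu$ has positive upper $(k+1)$-density at $\mathcal H^{k+1}$-a.e. point of $\operatorname{spt}\bar\mu\cap\{t>0\}$.* Put $\Phi_{y,\ell}=(4\pi\ell)^{-k/2}e^{-d_y^2/4\ell}$. Since $D^2d_y^2\ge2g$, the function $\Phi=\Phi_{y,t_1-t}$ satisfies
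$$\partial_t\Phi+\operatorname{tr}_\mu D^2\Phi+|D^\perp\Phi|^2/\Phi\le0 .$$
With (5.1), this gives Huisken's monotonicity: $\mu_t(\Phi_{y,t_1-t})$ is nonincreasing for $t<t_1$.

For $\bar\mu$-a.e. $(t_0,y)$, the measure $\mu_{t_0}$ has density at least $1$ at $y$. Letting $t_1\downarrow t_0$, we get
$$\mu_t(\Phi_{y,t_0-t})\ge1\qquad(0\le t<t_0).\tag{6.1}$$
By continuity in $(t_0,y)$, this holds at every point of $\operatorname{spt}\bar\mu$ with $t_0>0$.

Let $K_r=(t_0-r,t_0+r)\times B_r(y)$. Any Radon measure has finite upper $(k+1)$-density $\mathcal H^{k+1}$-almost everywhere. So we may assume $\int_{K_r}|H|^2d\bar\mu=O(r^{k+1})$. Suppose that $\bar\mu(K_r)=o(r^{k+1})$. Then $\int_{K_r}|H|\,d\bar\mu=o(r^{k+1})$ by Cauchy–Schwarz.

Apply (5.1) to a cutoff between $B_r(y)$ and $B_{2r}(y)$, and average the initial time over $(t_0-2r,t_0-r)$. For $t\in[t_0-r,t_0]$ this gives
$$\mu_t(B_r(y))\le\frac1r\bar\mu(K_{2r})+\frac2r\int_{K_{2r}}|H|\,d\bar\mu=o(r^k).$$
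Thus the function
$$e(r)=r^{-k}\sup\{\mu_t(B_r(y)):\max(0,t_0-r)\le t\le t_0\}$$
is bounded and tends to $0$ as $r\downarrow0$. For $\ell<\min(1,t_0)$ we have $\ell\le\sqrt\ell$, so summing over annuli gives
$$\mu_{t_0-\ell}(\Phi_{y,\ell})\le\sum_{j\ge1}\exp\big(-(j-1)^2/4\big)\,j^k\,e(j\sqrt\ell).$$
The right side tends to $0$ as $\ell\downarrow0$. This contradicts (6.1).

*Step 3: the vector $\mathbf v=\partial_t+H$ is tangent to $T$ at $\|T\|$-a.e. point.* By (5.1), the distribution $-\operatorname{div}(\mathbf v\bar\mu)-|H|^2\bar\mu$ is nonnegative on $\{t>0\}$. So $\operatorname{div}(\mathbf v\bar\mu)$ is a signed Radon measure there.

Up to a null set, $T$ is carried by countably many $(k+1)$-dimensional $C^1$ submanifolds. Fix one of them, $\Gamma$. Let $f$ be the density of the absolutely continuous part of $\bar\mu$ with respect to $\mathcal H^{k+1}\llcorner\Gamma$. By differentiation of measures, at $\mathcal H^{k+1}$-a.e. $z\in\Gamma\cap\{t>0\}$:

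- the $(k+1)$-dimensional blow-ups of $\bar\mu$ converge to $f(z)\,\mathcal H^{k+1}\llcorner T_z\Gamma$;
- the blow-ups of $\mathbf v\bar\mu$ converge to $f(z)\mathbf v(z)\,\mathcal H^{k+1}\llcorner T_z\Gamma$;
- $|\operatorname{div}(\mathbf v\bar\mu)|(B_r(z))=O(r^{k+1})$.

By the last property, the divergence of the blow-up at scale $r$ has local mass $O(r)$. So the limit is divergence free, which means that $f(z)\mathbf v(z)\in T_z\Gamma$. By Steps 1 and 2, $f>0$ at $\|T\|$-a.e. point of $\Gamma$. This proves Step 3.

*Step 4.* At such a point, the tangent plane of $T$ is spanned by a spatial $k$-plane and by $\partial_t+H'$, where $H'$ is the part of $H$ normal to that $k$-plane. On the tangent plane, the Jacobian of $\pi$ and the gradient of time satisfy
$$J\pi=\frac{|H'|}{\sqrt{1+|H'|^2}},\qquad|\nabla^Tt|=\frac1{\sqrt{1+|H'|^2}}.$$
The area formula, the coarea formula and property 3 now give
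$$\mathbf M(\pi_\#T)\le\int|H|\,|\nabla^Tt|\,d\|T\|=\int\!\!\int|H|\,d\|T_t\|\,dt\le\int\!\!\int|H|\,d\mu_t\,dt .\qquad∎$$

Since $T$ has compact support, $S=\pi_\#T$ is an integral current with $\partial S=T_0$.

**Proof of (B).** Combine Proposition 8 with Theorem 1.

**Proof of (A).** Use Proposition 8, Cauchy–Schwarz, and (5.2) with $G(M)=M^2/2$:
$$\operatorname{Fill}(T_0)^2\le\Big(\int_0^\tau\sqrt{M\mathcal W}\,dt\Big)^2\le\tau\int_0^\tau M\mathcal W\,dt\le\frac{\tau M_0^2}2 .$$

**Proof of (C).** The parabolic coarea formula [Her, Theorem D] applies to $(k+1)$-rectifiable sets $X$ of finite measure. It gives
$$\int_X\vartheta\,d\mathcal H_{par}^{k+2}=c_k\int\!\!\int_{X_t}\vartheta\,d\mathcal H^k\,dt=c_k\int\mathbf M(T_t)\,dt,$$
where $c_k$ is determined by $\mathcal H^{k+2}_{par}=c_k\mathcal L^{k+1}$ on $\mathbb R\times\mathbb R^k$.

By the isodiametric inequality, a subset of $\mathbb R\times\mathbb R^k$ of parabolic diameter $\delta$ has volume at most $\delta^2\omega_k(\delta/2)^k$. Cylinders attain this bound. Vitali's covering theorem then gives
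$$c_k=\frac{\omega_{k+2}}{4\omega_k}=\frac{\pi}{2(k+2)}.$$
By property 3 and Theorem 1, $\int\mathbf M(T_t)\,dt\le A_*(M_0)$. This proves (C).

**Equality and optimality.** The equality statements follow from Theorem 1. The track of a shrinking round sphere gives equality in (B) and (C). For $k=1$, the shrinking circle also gives equality in (A).

It remains to show that the constant in (A) is optimal for $k\ge2$. Let $T_0$ bound the $\varepsilon$-neighborhood of a unit sphere $S^{k-1}\subset\mathbb R^{k+1}$. Then $\operatorname{Fill}(T_0)/M_0=(1+o(1))\,\varepsilon/2$.

Choose a smooth function $f$ that equals $\frac12\operatorname{dist}(\cdot,S^{k-1})^2$ near $S^{k-1}$ and is bounded below by a positive constant elsewhere. On $\{f\le\varepsilon^2\}$, the Hessian of $f$ has two eigenvalues equal to $1$, and the others are $O(\varepsilon)$. So its trace on any $k$-plane is at least some $c=1-O(\varepsilon)$ there.

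Put $\psi=f+ct-\varepsilon^2/2$. Outside $\{f\le\varepsilon^2\}$ we have $\psi\ge\varepsilon^2/2$. Hence (5.1) gives
$$\mu_t(\psi_+^3)\le\int_0^t\!\!\int3\psi_+^2\,(c-\operatorname{tr}_{\mu_s}D^2f)\,d\mu_s\,ds\le C_\varepsilon\int_0^t\mu_s(\psi_+^3)\,ds .$$
By Gronwall's inequality, $\mu_t(\psi_+^3)=0$ for all $t$. So $\tau\le\varepsilon^2/2c$. Letting $\varepsilon\downarrow0$ shows that the constant $2$ in (A) cannot be increased. ∎
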